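# Bin Packing and Set Cover in subexponential time, up to logarithmically many items per bin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Bin Packing, Vector Bin Packing and Set Cover on $n$ items can be solved exactly in deterministic time $2^{o(n)}$ whenever a bin or set holds $o(\log n)$ items. The previous range was $o(\sqrt{\log n})$, and the new range cannot be extended to $O(\log n)$ unless the Log-Set Cover Conjecture fails. If $k$ items are exempt from the restriction, the time is $2^{k+o(n)}$. As a consequence, every Bin Packing instance can be packed into $\mathrm{OPT}+1$ bins in time $2^{o(n)}$. The main tool computes the multilinear top coefficient of a product of $n^{1+o(1)}$ polynomials, each in few variables, in time $2^{o(n)}$. The proofs are self-contained.

## 1. Introduction

Logarithms are binary, and $O^*$ hides factors polynomial in the input length.

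### Previous results

Bin Packing with $n$ items can be solved in time $O^*(2^n)$ [3]. Whether $O^*(1.99^n)$ is possible is a well-known open problem. Time $O^*((2-\varepsilon)^n)$ is known for a constant number of bins [13], for linearly many bins [12], and in general under the asymptotic rank conjecture [15].

Lassota, Łukasiewicz and Polak [11] solve Vector Bin Packing in randomized time $O^*(2^k)$ when $k$ items are designated as small and a bin can hold at most **two** of the others. They prove that the base 2 is optimal under the Strong Exponential Time Hypothesis (SETH).

Recent preprints [5, 14] refute the Exponential Time Hypothesis (ETH), and hence SETH. Building on them, Koana, Kumabe and Nederlof [9] solve Set Cover with sets of size at most $s$ in time
$$2^{O(sn\log\log n/\sqrt{\log n})},$$
and in subexponential time whenever $s=o(\sqrt{\log n})$. See also [16, 17]. To our knowledge this is the largest range known, both for Set Cover and for packing with $s$ items per bin.

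On the other side, the *Log-Set Cover Conjecture* of Krauthgamer and Trabelsi [10] asserts that for every $\varepsilon>0$ there is a constant $\Delta$ such that Set Cover with sets of size at most $\Delta\log n$ has no $O^*(2^{(1-\varepsilon)n})$ algorithm. We close the gap between $\sqrt{\log n}$ and $\log n$.

### New results

A *packing system* is a family $\mathcal F$ of subsets of an $n$-element set $V$ that contains all singletons, is closed under taking subsets, and has a polynomial-time membership test. An *optimal packing* is a partition of $V$ into the fewest members of $\mathcal F$. For Vector Bin Packing, $\mathcal F$ consists of the sets that fit in a bin. For Set Cover, it consists of the subsets of the input sets.

**Theorem 1.** Let $\mathcal F$ be a packing system, let $s$ be an integer with $1\le s\le\frac12\log n$, and put $\sigma=s/\log n$.

**(a)** If every member of $\mathcal F$ has at most $s$ elements, an optimal packing can be found deterministically in time
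$$O^*\!\left(2^{O(n\,\sigma^{1/2}\log^{5/2}(1/\sigma))}\right).$$

**(b)** Suppose we are given a set $T$ of $k$ elements such that every member of $\mathcal F$ has at most $s$ elements outside $T$. Then an optimal packing can be found deterministically in time
$$O^*\!\left(2^k\cdot 2^{O(n\,\sigma^{1/3}\log^{5/2}(1/\sigma))}\right).$$
Suppose in addition that $T$ is partitioned into *types* $T_i$, so that whether $S\in\mathcal F$ depends only on $S\setminus T$ and the numbers $|S\cap T_i|$. Then $2^k$ can be replaced by $\prod_i(|T_i|+1)$.

Part (a) replaces the linear dependence on $s$ in [9] by a square root. It is faster once $s\gg(\log\log n)^3$.

**Corollary 2.** There are deterministic algorithms for the following tasks.

1. Vector Bin Packing in time $O^*(2^{k+o(n)})$, given $k$ small items such that a bin can hold only $o(\log n)$ of the others.
2. For every fixed $\beta>0$ and a suitable constant $C=C(\beta)$, Bin Packing in time $O^*(2^{(1-\beta/2)n})$ whenever at least $\beta n$ items have size at least $C/\log n$.
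3. Packing an **arbitrary** Bin Packing instance into at most $\mathrm{OPT}+1$ bins in time $O^*(2^{o(n)})$.
4. Set Cover in time $O^*(2^{o(n)})$ if the sets have size $o(\log n)$, or if there are $n^{1+o(1)}$ sets of arbitrary size.
5. Counting the perfect matchings of a graph with $n$ vertices and $n^{1+o(1)}$ edges in time $2^{o(n)}$.

Item 1 raises the "two" of [11] to $o(\log n)$, at the price of a factor $2^{o(n)}$. All these results rest on the following theorem, in which $x^U=\prod_{e\in U}x_e$.

**Theorem 3.** Let $|U|\le n$ and $\frac{\log\log n}{\log n}\le\alpha\le\frac12$. Suppose we are given at most $n^{1+\alpha}$ multilinear polynomials $F_j\in\mathbb Z[x_e:e\in U]$, each involving at most $\log^2 n$ variables. Then the coefficient $[x^U]\prod_jF_j$ can be computed deterministically in time
$$O^*\!\left(2^{O(n\sqrt\alpha\,\log^2(1/\alpha))}\right).$$

**What remains open.** We do not obtain $O^*(1.99^n)$ for all Bin Packing instances. Our exact algorithm gives no exponential saving when almost all items have size $O(1/\log n)$.

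### Method and credit

We place the variables and the factors on a hypercube. Every translation of the hypercube is the sum of a short-range matrix and a matrix of very low rank. Consequently, modulo a single subspace of dimension $o(n)$, each factor can be rewritten using only nearby variables. We work in an exterior algebra, where such linear substitutions are legitimate.

After the rewriting, each term of the product has few interactions across *some* block of coordinates. Different terms need different blocks, so we run one dynamic program for each block.

Theorem 1(a) with $s=3$ already implies that ETH is false. That discovery belongs to [5, 14]. We use no result from those preprints, but we do not claim that our underlying mechanism differs from theirs. The contribution here is the range of parameters.

Interpolating parity on the middle Hamming layers is an idea from work on matrix rigidity [1]; see also [8]. Representing a commuting variable by two anticommuting ones is as in [4]. Sparsifying Set Cover by containers is due to [9], with related sparsifications in [16, 17]. Section 3 proves the version we need.

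## 2. Proof of Theorem 3

We may assume that $n$ is large. Put
$$r=\lceil\log(1/\alpha)\rceil,\quad B=\Big\lfloor\frac{\log n}{4r}\Big\rfloor,\quad d=rB,\quad K=2^d,\quad \rho=\lceil\sqrt{2\alpha}\,\log n\rceil .$$
The assumption on $\alpha$ gives
$$B\ge\frac{\log n}{8r},\qquad K\le n^{1/4},\qquad \log n\le n^\alpha,\qquad \exp\!\Big(-\frac{\rho^2}{2d}\Big)\le n^{-4\alpha}. \tag{1}$$
The $K$ points of $\{0,1\}^d$ are called *positions*. Distance means Hamming distance.

### 2.1 Translations are short-range plus low-rank

For $g\in\{0,1\}^d$, let $P_g$ be the permutation matrix with $P_g[u,v]=1$ exactly when $v=u\oplus g$.

**Lemma 4.** One can write $P_g=A_g+R_g$ over $\mathbb Q$, where $A_g[u,v]=0$ whenever $u$ and $v$ are at distance greater than $\rho$, and
$$\operatorname{rank}R_g\le 2K\exp(-\rho^2/2d).$$

*Proof.* Let $X_i$ be the permutation matrix that flips coordinate $i$, and put
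$$Q=\sum_{i:g_i=1}\frac{I-X_i}{2}.$$
The vectors $u\mapsto(-1)^{\chi\cdot u}$, for $\chi\in\{0,1\}^d$, form a common eigenbasis of $Q$ and $P_g$. The eigenvalues are $w$ and $(-1)^w$ respectively, where $w=|\{i:\chi_i=g_i=1\}|$.

At most $\rho+1$ integers $w$ satisfy $|w-|g|/2|\le\rho/2$. Choose a polynomial $\varphi$ of degree at most $\rho$ that equals $(-1)^w$ at these integers. Set $A_g=\varphi(Q)$ and $R_g=P_g-A_g$.

The matrix $Q$ is supported on pairs at distance at most 1, so $A_g$ is supported on pairs at distance at most $\rho$. The matrix $R_g$ annihilates every basis vector with $|w-|g|/2|\le\rho/2$. By Hoeffding's inequality, at most a $2\exp(-\rho^2/2d)$ fraction of the basis vectors violate this condition. ∎

### 2.2 Passing to an exterior algebra

In an exterior algebra over $\mathbb Q$, any linear forms $a,b$ satisfy $ab=-ba$, and hence $a^2=0$. An element is *even* if all its monomials have even degree. Even elements commute with everything.

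Let $E$ contain two copies $e',e''$ of each $e\in U$, so $|E|\le2n$. Take generators $\theta_e$ for $e\in E$, and substitute $x_e\mapsto\theta_{e'}\theta_{e''}$. These products commute and square to zero. The desired number is therefore the coefficient of
$$\Theta=\prod_{e\in U}\theta_{e'}\theta_{e''}$$
in the product of the substituted factors, which we still call $F_j$. Each factor is even and involves at most $2\log^2n\le2n^{2\alpha}$ generators.

### 2.3 Placing factors and generators

Distribute the factors evenly among the positions. Let $N_u\subseteq E$ index the generators that occur in the factors at position $u$. Each position receives at most $2n^{1+\alpha}/K$ factors, so $|N_u|\le4n^{1+3\alpha}/K$.

**Lemma 5.** In polynomial time one can partition $E$ into sets $E_v$, indexed by positions, such that for all $u,v$,
$$|E_v|\le\frac{4n}{K},\qquad |N_u\cap E_v|\le \ell:=\frac{6n^{1+3\alpha}}{K^2}.$$

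*Proof.* Consider nonnegative variables $y_{e,v}$ subject to
$$\sum_v y_{e,v}=1\quad\text{for all }e,$$
$$\sum_{e\in E}y_{e,v}=\frac{|E|}K\quad\text{for all }v,\qquad \sum_{e\in N_u}y_{e,v}=\frac{|N_u|}K\quad\text{for all }u,v.$$
This polytope contains the point $y\equiv1/K$. Compute a vertex. It has at most $|E|+K(K+1)$ nonzero coordinates, so at most $K(K+1)$ elements $e$ are assigned fractionally. Assign these elements arbitrarily. Each quantity to be bounded grows by at most $K(K+1)\le2n/K^2$. ∎

We say that $\theta_e$ is *located at* $v$ if $e\in E_v$.

### 2.4 Making every factor short-range

**Lemma 6.** In polynomial time one can find a space $H$ of linear forms in the $\theta_e$, of dimension $h\le12n/\log n$, together with decompositions
$$\theta_e=a_{u,e}+b_{u,e}\qquad(u\in\{0,1\}^d,\ e\in N_u).$$
Here $b_{u,e}\in H$, and $a_{u,e}$ is a linear combination of generators located within distance $\rho$ of $u$.

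*Proof.* Order each set $N_u\cap E_v$. Fix $g\in\{0,1\}^d$ and an integer $1\le i\le\ell$. For each position $v$, let $\psi_v$ be the generator indexed by the $i$-th element of $N_{v\oplus g}\cap E_v$. If there is no such element, let $\psi_v=0$. A nonzero $\psi_v$ is thus located at $v$.

By Lemma 4, for every $u$,
$$\psi_{u\oplus g}=\sum_vA_g[u,v]\,\psi_v+\sum_vR_g[u,v]\,\psi_v. \tag{2}$$
The first sum uses only generators within distance $\rho$ of $u$. As $u$ varies, the second sums span a space of dimension at most $\operatorname{rank}R_g$.

Let $H$ be the sum of these spaces over all $g$ and $i$. By (1),
$$\dim H\le K\ell\cdot2Kn^{-4\alpha}=12n^{1-\alpha}\le 12n/\log n.$$
Finally, let $e\in N_u$. Then $e$ is the $i$-th element of $N_u\cap E_v$ for some $v$ and $i$. Equation (2) with $g=u\oplus v$ is the required decomposition. ∎

We now replace the forms in $H$ by new generators. Choose a basis $w_i=\sum_e w_{i,e}\theta_e$ of $H$, for $1\le i\le h$. Adjoin $2h$ *auxiliary* generators $\xi_i,\eta_i$. Let $\iota$ be the linear map on $H$ with $\iota(w_i)=\xi_i$. Write $\operatorname{top}(\cdot)$ for the coefficient of $\Theta\prod_i\eta_i\xi_i$.

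For a factor $F_j$ at position $u$, define $\widetilde F_j$ by the substitution
$$\theta_e\mapsto a_{u,e}+\iota(b_{u,e}).$$
This is again an even element. Put
$$\omega=\prod_{i=1}^h\eta_i(\xi_i-w_i).$$

The substitution changes $\theta_e$ by $\iota(b_{u,e})-b_{u,e}$, which is a linear combination of the forms $\xi_i-w_i$. Each of these forms annihilates $\omega$. Hence $\omega\prod_j\widetilde F_j=\omega\prod_jF_j$. The $F_j$ contain no auxiliary generators, so
$$\operatorname{top}\Big(\omega\prod_j\widetilde F_j\Big)=\operatorname{top}\Big(\omega\prod_jF_j\Big)=[\Theta]\prod_jF_j .$$

No $\widetilde F_j$ contains any $\eta_i$. We may therefore replace $\omega$ by $\prod_i\big(1+\eta_i(\xi_i-w_i)\big)$ without changing the top coefficient. Since $\eta_i^2=0$,
$$1+\eta_i(\xi_i-w_i)=(1+\eta_i\xi_i)\prod_{e\in E}(1-w_{i,e}\eta_i\theta_e).$$
The desired number is thus
$$\operatorname{top}\Big(\prod_j\widetilde F_j\cdot\prod_i(1+\eta_i\xi_i)\cdot\prod_{i,e}(1-w_{i,e}\eta_i\theta_e)\Big). \tag{3}$$

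Keep $\widetilde F_j$ at the position of $F_j$. Place $1-w_{i,e}\eta_i\theta_e$ at the location of $\theta_e$, and place $1+\eta_i\xi_i$ anywhere.

Expression (3) has polynomially many factors, all even. Each uses only auxiliary generators and generators located within distance $\rho$ of its own position. Each has degree at most $2\log^2n$, so we can expand it explicitly into $2^{O(\log^3n)}$ monomials.

### 2.5 Evaluating the short-range product

Split the $d$ coordinates into $B$ blocks of $r$ coordinates. Consider a monomial of a factor at position $u$. An occurrence of $\theta_e$ in this monomial *crosses block $i$* if the location of $\theta_e$ differs from $u$ somewhere in block $i$. Auxiliary generators never cross.

Introduce commuting indeterminates $t_1,\dots,t_B$. Multiply each monomial of each factor by $\prod_it_i^{c_i}$, where $c_i$ counts its occurrences that cross block $i$. Let $Z(t_1,\dots,t_B)$ be the top coefficient of the resulting product. The factors are still even, so $Z$ does not depend on their order. We want $Z(1,\dots,1)$.

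Call a choice of one monomial from each factor *complete* if it uses every generator exactly once. Only complete choices contribute to $Z$. An occurrence crosses at most $\rho$ blocks, so $Z$ has total degree at most $\rho|E|\le2\rho n$. Every monomial of $Z$ therefore has degree at most
$$\kappa=\lfloor2\rho n/B\rfloor=O\big(n\sqrt\alpha\log(1/\alpha)\big)$$
in at least one $t_i$. **It thus suffices to compute $Z\bmod t_i^{\kappa+1}$ for each $i$**, because these $B$ polynomials together reveal every coefficient of $Z$.

Fix $i$. Group the positions into $2^r$ *cells* according to their coordinates in block $i$, and order the cells arbitrarily. Let $E^{<a}$, $E^a$ and $E^{>a}$ index the generators located before, in and after cell $a$. By Lemma 5,
$$|E^a|\le4n/2^r\le4\alpha n.$$

Multiply the factors one at a time, in order of their cells. After multiplying by a factor in cell $a$, discard every exterior monomial whose set $X\subseteq E$ of non-auxiliary generators violates
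$$|E^{<a}\setminus X|+|E^{>a}\cap X|\le\kappa. \tag{4}$$

*Correctness.* The final top coefficient is the sum over those complete choices whose prefixes all satisfy (4). Take a complete choice with at most $\kappa$ occurrences crossing block $i$, and a prefix ending in cell $a$.

- Every generator in $E^{>a}\cap X$ was supplied by a factor in a cell at most $a$.
- Every generator in $E^{<a}\setminus X$ will be supplied by a factor in a cell at least $a$.

All these occurrences cross block $i$, so (4) holds. Every discarded complete choice therefore contributes a multiple of $t_i^{\kappa+1}$. The result agrees with $Z$ modulo $t_i^{\kappa+1}$.

*Running time.* The number of retained exterior monomials is at most
$$\binom{2n}{\le\kappa}\cdot2^{4\alpha n}\cdot2^{2h}=2^{O(n\sqrt\alpha\log^2(1/\alpha))}.$$
The coefficient of each is a polynomial in the $t_i$ with at most $(2n+1)^B=2^{O(\log^2n)}$ terms.

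The linear algebra above produces polynomially many rationals of polynomial bit length, so they have a common denominator of polynomial bit length. After clearing it, every number in the computation is a sum of at most $2^{\operatorname{poly}(n)}$ products of polynomially many integers of polynomial bit length. All arithmetic therefore has polynomial cost. This proves Theorem 3. ∎

## 3. Reducing the number of candidate bins

**Lemma 7.** Let $\mathcal G$ be a family of nonempty subsets of an $n$-element set $V$, each of size at most $s$, and let $s/n\le\gamma\le1/2$. In time polynomial in $n$, $|\mathcal G|$ and $(e/\gamma)^{\gamma n}$, one can list at most $(e/\gamma)^{\gamma n}$ subfamilies of $\mathcal G$, called *containers*, with two properties.

1. Each container has at most $3n(6/\gamma)^s$ members.
2. If $X\subseteq V$ can be partitioned into members of $\mathcal G$, then some container includes such a partition with the fewest possible parts.

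*Proof.* Give the $j$-th member of $\mathcal G$ weight $2^{|\mathcal G|+1}+2^j$. Distinct subfamilies then have distinct total weights, and a subfamily with fewer members is lighter.

Call a family of disjoint members *canonical* if it is the lightest partition of its union. A canonical family is determined by its union. Every subfamily of a canonical family is canonical, since otherwise we could replace it by a lighter one.

Put $q=\lfloor\gamma n/s\rfloor$, $R=\binom n{\le qs}$ and $\Lambda=\lceil(6/\gamma)^s\rceil$. Since $\gamma n/2\le qs\le\gamma n$,
$$R\le(e/\gamma)^{\gamma n}\qquad\text{and}\qquad R\le(2e/\gamma)^{qs}<\Lambda^q .$$
There are at most $R$ canonical families with at most $q$ members. Dynamic programming over the subsets of size at most $qs$ finds them all.

Let $N(Q)$ be the number of canonical families with exactly $q$ members that include $Q$. For each canonical $Q$ with $|Q|<q$, define a container $\mathcal C_Q$. If $N(Q)=0$, put $\mathcal C_Q=Q$. Otherwise put
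$$\mathcal C_Q=Q\cup\{S\in\mathcal G\setminus Q:\ N(Q\cup\{S\})\ge N(Q)/\Lambda\}.$$
Since $\sum_{S\notin Q}N(Q\cup\{S\})\le qN(Q)$, we have $|\mathcal C_Q|\le q+q\Lambda$. This gives property 1.

For property 2, let $P$ be the canonical partition of $X$. If $|P|<q$, then $P\subseteq\mathcal C_P$. Otherwise start from $Q=\emptyset$. While $|Q|<q$ and $P\not\subseteq\mathcal C_Q$, add a member of $P\setminus\mathcal C_Q$ to $Q$.

We always have $N(Q)\ge1$, because $Q$ extends to a $q$-member subfamily of $P$. Each step divides $N(Q)$ by more than $\Lambda$, and $N(\emptyset)\le R<\Lambda^q$. The process therefore takes fewer than $q$ steps, and it ends with $P\subseteq\mathcal C_Q$. ∎

## 4. Proof of Theorem 1

We may assume that $\sigma$ is below a small absolute constant, since otherwise dynamic programming in time $O^*(3^n)$ meets the bounds. If no types are given, let every element of $T$ be its own type. Choose parameters as follows.

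- In case (a), put $T=\emptyset$, $\delta=0$ and $s'=s$.
- In case (b), put $\delta=\sigma^{1/3}$ and $s'=\lceil s/\delta\rceil$.

Let $\tau=s'/\log n$. Thus $\tau=\sigma$ in case (a), and $\tau=\Theta(\sigma^{2/3})$ in case (b).

Let $\mathcal G$ consist of the nonempty members of $\mathcal F$ of size at most $s'$. It can be listed with $2^{O(\log^2n)}$ membership tests. Apply Lemma 7 with size bound $s'$ and $\gamma=\tau$. We obtain $2^{O(n\tau\log(1/\tau))}$ containers, each of size at most
$$3n(6/\tau)^{s'}\le n^{1+\alpha},\qquad\text{where }\alpha=3\tau\log(1/\tau).$$
Since $\tau\ge1/\log n$ and $\tau$ is small, this $\alpha$ lies in the range allowed by Theorem 3.

### A generating polynomial

Enumerate all pairs consisting of a container $\mathcal C$ and a set $D\subseteq V\setminus T$ with $|D|\le\delta n$. For each pair, make every element of $D$ an additional singleton type, and put $U=V\setminus(T\cup D)$.

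Denote all the types by $T_i$. Put $\mu_i=|T_i|$, and introduce a variable $y_i$ for each type. For $S\subseteq V$, define
$$\operatorname{mon}(S)=x^{S\cap U}\prod_iy_i^{|S\cap T_i|}.$$
Whether $S\in\mathcal F$ depends only on this monomial.

Let $f(y)$ be the sum of the distinct monomials $\operatorname{mon}(S)$ over nonempty $S\in\mathcal F$ with $S\subseteq T\cup D$. Define
$$\Phi(x,y,z)=(1+zf(y))^n\prod_{S\in\mathcal C}\big(1+z\operatorname{mon}(S)\big).$$

**Claim.** The optimum is the least $m$ such that $[z^mx^Uy^\mu]\Phi>0$ for some pair $(\mathcal C,D)$.

*Proof.* A term contributing to this coefficient specifies $m$ members of $\mathcal F$. Their intersections with $U$ partition $U$, and their type counts sum to $\mu$. Reassigning elements within each type turns them into a partition of $V$ into $m$ members of $\mathcal F$.

Conversely, take an optimal packing, and call a part *large* if it has more than $s'$ elements. Let $D$ be the set of elements outside $T$ that lie in large parts. In case (a) there are no large parts. In case (b) there are at most $n/s'$, so $|D|\le sn/s'\le\delta n$.

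The large parts lie in $T\cup D$, so they are represented in $f$. By Lemma 7, some container partitions the union of the remaining parts without increasing their number. This yields a contributing term with $m$ at most the optimum. ∎

### Extracting the coefficient

We remove the variables $y$ by inclusion–exclusion, as in [3]. Let $A(y)$ be the homogeneous part of degree $|\mu|=\sum_i\mu_i$ of $[z^mx^U]\Phi$. Then
$$\Big(\prod_i\mu_i!\Big)\,[y^\mu]A=\sum_{0\le\nu\le\mu}(-1)^{|\mu|-|\nu|}\prod_i\binom{\mu_i}{\nu_i}\,A(\nu). \tag{5}$$
Indeed, the $\mu_i$-th finite difference of $y_i^a$ is zero for $a<\mu_i$ and equals $\mu_i!$ for $a=\mu_i$. Every monomial of degree $|\mu|$ other than $y^\mu$ has some exponent below the corresponding $\mu_i$.

The sum in (5) has $J=\prod_i(\mu_i+1)$ terms. With a new indeterminate $\zeta$,
$$A(\nu)=[z^m\zeta^{|\mu|}x^U]\,\Phi(x,\zeta\nu,z).$$

We can list $f$ with $J$ membership tests. Evaluating one variable at a time (Yates's algorithm) then gives $f(\zeta\nu)$ for all $\nu$ in total time $O^*(J)$.

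For fixed $\nu$, the expression $[x^U]\Phi(x,\zeta\nu,z)$ is a polynomial in $\zeta$ and $z$ of degree $\operatorname{poly}(n)$. We interpolate it from polynomially many integer points. At each point, $(1+zf)^n$ is a known scalar, and Theorem 3 applies to the product over $\mathcal C$.

One pair $(\mathcal C,D)$ therefore costs
$$O^*\!\left(J\cdot2^{O(n\sqrt\tau\log^{5/2}(1/\tau))}\right).$$
The number of containers is absorbed in this bound, which gives the time in (a). In case (b), enumerating $D$ and including its singleton types in $J$ cost a further factor $2^{O(n\delta\log(1/\delta))}$. Substituting the values of $\tau$ and $\delta$ gives the time in (b).

### Recovering a packing

The computation still works if monomials are deleted from the factors of $\Phi$, with the $n$ copies of $1+zf$ treated separately. All coefficients are nonnegative. So if we split the monomials of one factor into two halves, at least one half keeps the target coefficient positive.

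After polynomially many such tests, one monomial remains in each factor. These monomials give an optimal packing, as in the Claim. ∎

## 5. Proof of Corollary 2

**1.** Apply Theorem 1(b) with $T$ the set of small items.

**2.** Let $T$ consist of the items smaller than $C/\log n$. Then $|T|\le(1-\beta)n$, and a bin holds at most $(\log n)/C$ other items. Hence $\sigma\le1/C$. For large enough $C$, the second factor in Theorem 1(b) is at most $2^{\beta n/2}$.

**3.** We use linear grouping [6]. Put $s=\lceil(\log n)^{1/4}\rceil$. Sort the items of size at most $1/s$ in nonincreasing order, and cut them into consecutive groups $G_1,G_2,\dots$ of $s$ items. The last group may be shorter.

Pack $G_1$ into one extra bin. For $i\ge2$, round every item of $G_i$ up to the largest size in $G_i$. The rounded items of $G_i$ fit in the places of the original items of $G_{i-1}$. The remaining instance therefore needs at most $\mathrm{OPT}$ bins.

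Use the rounded groups as types. Then $\prod_i(|T_i|+1)\le(s+1)^{n/s}$, and a bin holds fewer than $s$ other items. Theorem 1(b) solves the remaining instance exactly in time
$$O^*\!\left(2^{O\left(n(\log\log n)^{5/2}/(\log n)^{1/4}\right)}\right).$$

**4.** For sets of size $o(\log n)$, apply Theorem 1(a).

Now suppose there are $n^{1+o(1)}$ sets. From a minimum cover, repeatedly select a set that covers more than $\log^2n$ elements not covered by earlier selections. At most $n/\log^2n$ sets are selected, so all possibilities can be enumerated in time $2^{O(n/\log n)}$.

Let $U$ be the set of elements left uncovered. Keep only the sets $S$ with $|S\cap U|\le\log^2n$. For the correct selection, these include the rest of the minimum cover. Some $m$ of the kept sets cover $U$ exactly when
$$[z^mx^U]\prod_S\Big(1+z\prod_{e\in S\cap U}(1+x_e)\Big)>0.$$
Apply Theorem 3 with $\alpha=o(1)$, interpolating in $z$.

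**5.** With $U$ the vertex set, the number of perfect matchings is $[x^U]\prod_{uv}(1+x_ux_v)$, where the product is over the edges. Apply Theorem 3. ∎

## 6. The logarithmic threshold

**Proposition 8.** Assume the Log-Set Cover Conjecture. For every $\varepsilon>0$ there is a constant $\Delta$ such that Vector Bin Packing has no $O^*(2^{(1-\varepsilon)n})$ algorithm, even when a bin can hold at most $\Delta\log n$ items.

*Proof.* Take $\Delta$ from the conjecture for $\varepsilon/2$. Consider a Set Cover instance with sets of size at most $s=\lfloor\Delta\log n\rfloor$, in which every element lies in some set.

Create one item for each element. Create a dimension for every set $N$ of elements that has $2\le|N|\le s+1$ and is contained in no input set. In this dimension, the items of $N$ have size $1/(|N|-1)$ and all other items have size zero.

A bin overflows in this dimension exactly when it contains $N$. Hence the feasible bins are exactly the subsets of the input sets, and the two instances have the same optimum.

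The new instance has length $2^{O(\log^2n)}$. The assumed algorithm would therefore solve the Set Cover instance in time $O^*(2^{(1-\varepsilon/2)n})$, a contradiction. ∎

Under this conjecture, the $o(\log n)$ range for Set Cover and Vector Bin Packing cannot be extended to $O(\log n)$. Declaring all items small also shows that the base 2 in the algorithm of [11] remains optimal under a hypothesis other than SETH.
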